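\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\OO}{\mathbf{O}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Hl}{H_{\mathrm{lim}}}
\newcommand{\Vl}{V_{\mathrm{lim}}}

\begin{document}

\title[A reciprocity law for conjugate varieties]{Adelic twists of quadratic forms and a reciprocity law for conjugate varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective complex variety of even dimension and let $\sigma$ be an automorphism of $\CC$. \'Etale cohomology provides an adelic isometry between the Betti quadratic forms of $X$ and of its conjugate $\sigma X$. We compute its spinor norm. Up to a determinant of the lower cohomology, which is trivial for surfaces and for complete intersections, it is a power of the cyclotomic character prescribed by the Hodge numbers. For surfaces, this extends the reciprocity law on the components of orthogonal Shimura varieties to period spaces of arbitrary geometric genus. It also determines the transcendental lattice of $\sigma X$ whenever that lattice is indefinite: if $p_g$ is even, all conjugates have the same lattice, and if $p_g$ is odd, they realize every lattice in its genus. The proof uses algebraic cobordism.
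\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n=2m\geq 2$ over $\CC$, let $\sigma\in\mathrm{Aut}(\CC)$ and let $\sigma X:=X\otimes_{\CC,\sigma}\CC$. We write $\Lambda(X)$ for the group $H^n(X(\CC),\Z(m))$ modulo torsion, endowed with its intersection form $q$. The manifolds $X(\CC)$ and $\sigma X(\CC)$ need not be homeomorphic \cite{Serre64}. Nevertheless \'etale cohomology gives an isometry
$$\sigma_*:\Lambda(X)\otimes\Zh\stackrel{\sim}{\longrightarrow}\Lambda(\sigma X)\otimes\Zh$$
which sends the class of an algebraic cycle to the class of its conjugate. We ask how $\sigma_*$ is placed with respect to the two integral structures. For abelian varieties and K3 surfaces, questions of this kind are answered by complex multiplication and the theory of canonical models. No such theory is available for a general variety.

In the language of Cassou-Nogu\`es and Morin \cite{CM}, the spaces $\Lambda(X)_{\Q}$ and $\Lambda(\sigma X)_{\Q}$ are the values of two fiber functors on the orthogonal motive $h^n(X)(m)$. They are isometric by the Hasse-Minkowski theorem, so the invariants $\delta^1_q$ and $\delta^2_q$ of \cite{CM} vanish on the torsor which compares these functors. This torsor has a distinguished point over the ring $\A$ of finite adeles of $\Q$, and therefore has secondary invariants. We set
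$$E:=\Big(\prod_{\ell}\{\pm1\}\Big)/\{\pm1\},\qquad I^+:=\A^{\times}/\Q_{>0}^{\times}\A^{\times2}=\Zh^{\times}/\Zh^{\times2},\qquad I:=I^+/\{\pm1\}.$$
Choose an isometry $u:\Lambda(\sigma X)_{\Q}\rightarrow\Lambda(X)_{\Q}$. The determinant and the spinor norm of the adelic orthogonal transformation $u\circ\sigma_*$ define classes $\varepsilon(X,\sigma)\in E$ and $\theta(X,\sigma)\in I$, which are independent of $u$. Let $e(X,\sigma)\in I$ be the product, over $0\leq a<m$, of the determinants in rational bases of the maps
$$\sigma_*:H^{2a}(X(\CC),\Q(a))\otimes\A\longrightarrow H^{2a}(\sigma X(\CC),\Q(a))\otimes\A.$$
Finally, let $\kappa:\mathrm{Aut}(\CC)\rightarrow\Zh^{\times}$ be the cyclotomic character, and put
$$h(X):=\sum_{a<m}(m-a)\,h^{a,n-a}(X).$$

\begin{thm}\label{main}
For every smooth projective complex variety $X$ of even dimension and every $\sigma\in\mathrm{Aut}(\CC)$, we have $\varepsilon(X,\sigma)=1$ and
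$$\theta(X,\sigma)=\kappa(\sigma)^{h(X)}\cdot e(X,\sigma)\quad\mbox{in } I.$$
\end{thm}

The class $e(X,\sigma)$ is always represented by a family of signs. It is trivial for all surfaces, and for complete intersections of ample divisors in products of flag varieties, abelian varieties, curves and surfaces (Proposition \ref{prop-e}). It would be trivial in general if the motivic Galois group of $\CC$ were connected, as expected (compare \cite{CM} Section 6). We do not prove this conjecture, and we do not know how to remove the factor $e(X,\sigma)$ in general.

In Section 6, we refine Theorem \ref{main} for surfaces by taking the real place into account. Let $T(X)\subset\Lambda(X)$ be the orthogonal complement of the divisor classes. The real part of $H^{2,0}\oplus H^{0,2}$ is a maximal positive subspace of $T(X)_{\R}$. It is oriented by the complex structure of $H^{2,0}$; we call this the \emph{Hodge orientation}.

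\begin{thm}\label{surfaces}
Let $X$ be a smooth projective complex surface, and let $u:T(\sigma X)_{\Q}\rightarrow T(X)_{\Q}$ be an isometry which respects the Hodge orientations. Then the spinor norm of $u\circ\sigma_*$ is equal to $\kappa(\sigma)^{p_g(X)}$ in $I^+$.
\end{thm}

Thus conjugation multiplies the connected component of the period point of a marked surface by $\kappa(\sigma)^{p_g}$ (Corollary \ref{cor-period}). For $p_g=1$ this is the rule given by Deligne's reciprocity law for the components of a Shimura variety (\cite{Deligne79} 2.6.3). For $p_g\geq2$ the period space is not a Shimura variety.

In Section 7, we apply these results to integral lattices. Let $T$ be an indefinite lattice of rank $\geq3$. By the theory of Eichler and Kneser, the isometry classes in the genus of $T$ are indexed by a finite quotient $I(T)$ of $I$ (Proposition \ref{prop-genus}). Through $\kappa$, this quotient is the Galois group of a real multiquadratic field $F(T)$.

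\begin{thm}\label{lattices}
Let $N\subset\Lambda(X)$ be a non-degenerate sublattice generated by classes of algebraic cycles. Let $T\subset\Lambda(X)$ and $T^{\sigma}\subset\Lambda(\sigma X)$ be the orthogonal complements of $N$ and of $\sigma_*N$. Assume that $T$ is indefinite of rank $\geq3$ and that $e(X,\sigma)=1$.
\begin{enumerate}
\item The class of $T^{\sigma}$ in $I(T)$ is $\kappa(\sigma)^{h(X)}$.
\item The following assertions are equivalent.
\begin{enumerate}
\item We have $\kappa(\sigma)^{h(X)}=1$ in $I$.
\item For every integer $r\geq1$, there is an isometry $\Lambda(X)\stackrel{\sim}{\rightarrow}\Lambda(\sigma X)$ which agrees with $\sigma_*$ on $N$ and is congruent to $\sigma_*$ modulo $r$.
\end{enumerate}
\end{enumerate}
\end{thm}

For surfaces we obtain the following dichotomy.

\begin{cor}\label{cor-surf}
Let $X$ be a connected smooth projective complex surface with $p_g>0$ and with Picard number $\rho<h^{1,1}$.
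\begin{enumerate}
\item If $p_g$ is even, then $T(\sigma X)\simeq T(X)$ for every $\sigma$.
\item If $p_g$ is odd, then every lattice in the genus of $T(X)$ is isometric to some $T(\sigma X)$, and $T(\sigma X)\simeq T(X)$ if and only if $\sigma$ is the identity on $F(T(X))$. Every field of definition of $X$ contains $F(T(X))$. In particular, if $X$ is defined over $\Q$, then $T(X)$ is alone in its genus.
\item Assume that $X(\CC)$ and $\sigma X(\CC)$ are simply connected, and that $p_g$ is even or $\sigma$ fixes the roots of unity. Then for every $r\geq1$ there is an orientation preserving homeomorphism $\sigma X(\CC)\rightarrow X(\CC)$ which induces $\sigma_*$ on the N\'eron-Severi group and on $H^2(-,\mu_r)$.
\end{enumerate}
\end{cor}

The closest earlier results concern K3 surfaces. For these, statements of the above kind come from Deligne's law and from the rationality of the period map \cite{Rizov}. For K3 surfaces of Picard number $20$, whose transcendental lattice is definite of rank $2$, Shimada \cite{Shimada} and Sch\"utt \cite{Schutt} used complex multiplication to show that the conjugates fill out a genus. When $\sigma$ fixes a field of definition of $X$, the class $\theta(X,\sigma)$ is the spinor norm of a Galois representation. It then enters the class $sp_2$ of \cite{CM}, and for Frobenius elements it is closely related to the square classes studied by Elsenhans and Jahnel \cite{EJ}. Arguments with Frobenius elements do not apply to a general $\sigma$, which compares two different Betti lattices. The equality $\varepsilon=1$ belongs to the circle of results of Saito and Terasoma on the determinant of cohomology \cite{Saito94}, \cite{ST}. Our proof gives it at no extra cost, and we claim no priority for it. The formula for $\theta$ is the one suggested by the conjectural lifting of orthogonal motives to spinor groups (\cite{Serre94} Section 8, \cite{Patrikis}).

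To prove Theorem \ref{main}, we correct $\theta$ by the determinants of half of the remaining cohomology groups. This device, and the numerical invariants which come with it, are borrowed from Saito's graded Stiefel-Whitney classes \cite{Saito12}. We show in Section 4 that the corrected class satisfies the double point relation of Levine and Pandharipande \cite{LP}. It can then be evaluated on generators of the cobordism ring, as in Hirzebruch's proof of the signature theorem. P\'al \cite{Pal} has recently used algebraic cobordism in his study of $\ell$-adic intersection forms in positive characteristic, and he points out there the use one could make of a direct proof of cobordism invariance.

\tableofcontents

\section{Preliminaries}

Quadratic spaces are non-degenerate and are given by a symmetric bilinear form $q$. Varieties are equidimensional but need not be connected.

\subsection{Spinor norms}\label{sect-spin}
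Let $V$ be a quadratic space over a field $k$ of characteristic $0$. We normalize the spinor norm $sp:\OO(V)(k)\rightarrow k^{\times}/k^{\times2}$ by requiring that $sp(s_v)=-q(v,v)$ for the reflection $s_v$ in a non-isotropic vector $v$. We shall use two facts.
\begin{itemize}
\item A unipotent element is a square, so its determinant and its spinor norm are trivial.
\item If $V=L\oplus L^{\vee}$ is hyperbolic and $a\in \mathrm{GL}(L)$, then $a\oplus(a^{\vee})^{-1}$ has determinant $1$ and spinor norm $\det(a)$.
\end{itemize}
The first fact reduces the second to the case $\dim L=1$. In that case the element is $s_{x-y}s_{x-ay}$, where $x\in L$ and $y\in L^{\vee}$ are dual bases.

Let $k=\R$. The maximal positive definite subspaces of $V$ form a contractible space, so an orientation of one of them determines an orientation of all of them. We call it a \emph{positive orientation} of $V$. Looking at reflections, one sees that an isometry $g$ preserves it if and only if $sp(g)>0$.

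Let $k=\Q$ and $g=(g_{\ell})\in\OO(V)(\A)$. For almost all $\ell$, the element $g_{\ell}$ preserves a unimodular lattice, and $sp(g_{\ell})$ is the class of a unit (\cite{OMeara} \S92). Hence the determinant and the spinor norm give continuous homomorphisms to profinite groups
$$\varepsilon:\OO(V)(\A)\rightarrow E,\qquad\theta^+:\OO(V)(\A)\rightarrow I^+,\qquad\theta:\OO(V)(\A)\rightarrow I.$$
The maps $\varepsilon$ and $\theta$ are trivial on $\OO(V)(\Q)$. On this subgroup $\theta^+$ takes the value $1$ or $-1$, according as a positive orientation of $V_{\R}$ is preserved or reversed.

\subsection{Indefinite lattices}
Let $V$ be an indefinite quadratic space of dimension $\geq3$ over $\Q$. The following results are classical (\cite{OMeara} \S\S91, 92, 101 and 104).
\begin{itemize}
\item The spinor norm maps $\SO(V)(\Q)$ onto $\Q^{\times}/\Q^{\times2}$, and $\SO(V)(\A)$ onto $\A^{\times}/\A^{\times2}$.
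\item (Strong approximation.) An element of $\SO(V)(\A)$ whose local spinor norms are all trivial lies in the closure of $\SO(V)(\Q)$.
\item Every non-zero quadratic $\Z_{\ell}$-lattice has an automorphism of determinant $-1$.
\end{itemize}
Let $O^0\subset\OO(V)(\A)$ be the kernel of $\varepsilon$. For a lattice $T\subset V$ and $g\in\OO(V)(\A)$ we set $gT:=V\cap g(T\otimes\Zh)$. We denote by $O^0_T$ the stabilizer of $T$ in $O^0$, and we put $I(T):=I/\theta(O^0_T)$.

\begin{prop}\label{prop-genus}
The map $\theta:O^0\rightarrow I$ is surjective, and its kernel is the closure of $\OO(V)(\Q)$. The rule $gT\mapsto\theta(g)$, for $g\in O^0$, is a bijection from the set of isometry classes in the genus of $T$ onto $I(T)$.
\end{prop}
\begin{proof}
Surjectivity follows from the first result above. The kernel is closed and contains $\OO(V)(\Q)$. Conversely, let $g$ lie in the kernel. After multiplying $g$ by a rational reflection if necessary, we have $g\in\SO(V)(\A)$. After multiplying it by an element of $\SO(V)(\Q)$, all its local spinor norms are trivial, and strong approximation applies.

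By the third result, each lattice in the genus of $T$ is isometric to $gT$ for some $g\in O^0$. The set of isometry classes is therefore $\OO(V)(\Q)\backslash O^0/O^0_T$. Since $O^0_T$ is open in $O^0$, we may replace $\OO(V)(\Q)$ with its closure in this double quotient.
\end{proof}

\subsection{Double point cobordism}\label{sect-cob}
A \emph{double point degeneration} is a morphism $\pi:\mathcal{Y}\rightarrow\mathbf{P}^1$, where $\mathcal{Y}$ is a smooth projective complex variety of dimension $n+1$, whose scheme-theoretic fiber over $0$ is a union $A\cup B$ of two smooth divisors meeting transversally. Any of $A$, $B$ and $D:=A\cap B$ may be empty. The normal bundles $N_{D/A}$ and $N_{D/B}$ are dual to each other. Let $P:=\mathbf{P}(\mathcal{O}_D\oplus N_{D/A})$, and let $Y$ be the fiber over a regular value $\zeta$. The \emph{double point relation} is
$$[Y]=[A]+[B]-[P].$$
Let $\omega_n$ be the free abelian group on the connected smooth projective complex varieties of dimension $n$, modulo these relations.

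\begin{thm}[Levine-Morel \cite{LM}, Levine-Pandharipande \cite{LP}]\label{thm-cob}
The map $X\mapsto X(\CC)$ induces an isomorphism from $\omega_n$ to the complex cobordism group $MU_{2n}$.
\end{thm}

In particular, Chern numbers are defined on $\omega_n$. By a theorem of Milnor (see \cite{Stong} Chapter VII), it also follows that $\omega_n$ is generated by products of projective spaces and of smooth hypersurfaces of bidegree $(1,1)$ in $\mathbf{P}^a\times\mathbf{P}^b$. Such a hypersurface is a projective bundle over a projective space. Hence $\omega_n$ is generated by varieties whose cohomology is spanned by algebraic classes.

\section{Adelic twists of quadratic forms}

\subsection{The category $\mathcal{T}$}
Let $\mathcal{T}$ be the category of triples $M=(M',M'',\varphi)$, where $M'$ and $M''$ are finite dimensional $\Q$-vector spaces and $\varphi:M'\otimes\A\rightarrow M''\otimes\A$ is an $\A$-linear isomorphism. A morphism is a pair of $\Q$-linear maps commuting with $\varphi$. Kernels, cokernels, tensor products and duals are formed componentwise. Thus $\mathcal{T}$ is a Tannakian category with two fiber functors. An object is \emph{trivial} if $\varphi(M')=M''$. A subquotient of a trivial object is trivial.

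We denote by $d(M)\in I$ the determinant of $\varphi$ in rational bases. The group $I$ is killed by $2$. Hence $d(M^{\vee})=d(M)$, and the product of the classes $d$ over all terms of a finite exact sequence is $1$. If $M'_{\R}$ and $M''_{\R}$ are oriented, then oriented bases give a lift $d^+(M)\in I^+$.

\subsection{Orthogonal objects}
An \emph{orthogonal object} of $\mathcal{T}$ is an object for which $M'$ and $M''$ are quadratic spaces and $\varphi$ is an isometry. We call it \emph{balanced} if $M'$ and $M''$ have the same signature. In that case the Hasse-Minkowski theorem gives an isometry $u:M''\rightarrow M'$. We call it \emph{oriented} if positive orientations of $M'_{\R}$ and $M''_{\R}$ are given. We then put $\sgn(u)=1$ if $u$ respects them, and $\sgn(u)=-1$ otherwise.

\begin{defn}
For a balanced orthogonal object $M$ we set $\varepsilon(M):=\varepsilon(u\varphi)$ and $\theta(M):=\theta(u\varphi)$. If $M$ is oriented, we set $\theta^+(M):=\sgn(u)\,\theta^+(u\varphi)$.
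\end{defn}

By Section \ref{sect-spin}, these classes do not depend on $u$. They are multiplicative in orthogonal sums. For a trivial object we may take $u=\varphi^{-1}$, so that $\varepsilon=1$ and $\theta=1$. For a trivial negative definite object we also have $\theta^+=1$, the zero space being given its standard orientation.

Let $V$ be a real quadratic space, let $W\subset V$ be a subspace with $W^{\perp}\subset W$, and let $U\subset V$ be a maximal positive subspace. Then $U\cap W$ embeds as a positive subspace of $W/W^{\perp}$. Counting dimensions, we see that its image is maximal and that the sequence
\begin{equation}\label{orient}
0\longrightarrow U\cap W\longrightarrow U\longrightarrow V/W\longrightarrow0
\end{equation}
is exact. A positive orientation of $W/W^{\perp}$ and an orientation of $V/W$ therefore induce a positive orientation of $V$. By continuity, it does not depend on $U$.

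\begin{lem}\label{reduction}
Let $M$ be a balanced orthogonal object, let $W\subset M$ be a subobject with $W^{\perp}\subset W$, and let $G:=W/W^{\perp}$. Then $G$ is balanced, and
$$\varepsilon(M)=\varepsilon(G),\qquad\theta(M)=\theta(G)\cdot d(M/W).$$
If $M$ is oriented by means of orientations of $G$ and of $M/W$, then $\theta^+(M)=\theta^+(G)\cdot d^+(M/W)$.
\end{lem}
\begin{proof}
Choose an isotropic complement $L'$ of $W'$ in $M'$. It identifies $M'$ with the orthogonal sum of $G'$ and of the hyperbolic space $L'\oplus L'^{\vee}$, where $L'^{\vee}=W'^{\perp}$. Do the same for $M''$. Then $G'$ and $G''$ have the same signature. Choose an isometry $u_0:G''\rightarrow G'$ and a linear isomorphism $b:L''\rightarrow L'$, and let $u:=u_0\oplus b\oplus(b^{\vee})^{-1}$.

The element $u\varphi$ preserves $W'\otimes\A$. It is therefore the product of an element with unipotent components and of $g_0\oplus a\oplus(a^{\vee})^{-1}$, where $g_0=u_0\varphi_G$ and $a=b\varphi_{M/W}$. By Section \ref{sect-spin}, we have $\det(u\varphi)=\det(g_0)$ and $sp(u\varphi)=sp(g_0)\det(a)$. In the oriented case, $\sgn(u)$ is the product of $\sgn(u_0)$ and of the sign by which $b$ changes the orientation. All three formulas follow.
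\end{proof}

\subsection{Conjugate varieties}\label{sect-conj}
From now on we fix $\sigma$ and we write $\kappa:=\kappa(\sigma)$. Let $X$ be a projective complex variety. Artin's comparison theorem identifies $H^i(X(\CC),\Z(j))\otimes\Zh$ with $\varprojlim_r H^i(X_{\mathrm{et}},\mu_r^{\otimes j})$. The projection $\sigma X\rightarrow X$ is an isomorphism of schemes, and $\sigma_*$ denotes the pull-back along it. We obtain an object
$$H^i(X)(j):=\big(H^i(X(\CC),\Q(j)),\,H^i(\sigma X(\CC),\Q(j)),\,\sigma_*\big)$$
of $\mathcal{T}$. Restriction maps, Mayer-Vietoris boundaries and cup products are morphisms in $\mathcal{T}$. On smooth varieties, so are trace maps, Gysin maps and cycle classes. In particular, algebraic classes span a trivial subobject of $H^{2a}(X)(a)$. On the object $\Q(1)$ the map $\varphi$ is multiplication by $\kappa$, so that
\begin{equation}\label{twist}
d(M(j))=d(M)\cdot\kappa^{j\dim M}.
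\end{equation}
Let $X$ be smooth, with Betti numbers $b_i$, and let $i$ be odd. The hard Lefschetz theorem gives a perfect alternating pairing $H^i(X)\otimes H^i(X)\rightarrow\Q(-i)$ in $\mathcal{T}$. Its Pfaffian is an isomorphism
\begin{equation}\label{pfaff}
\det H^i(X)\simeq\Q(-ib_i/2).
\end{equation}

Let $X$ be smooth of dimension $n=2m$. The varieties $X$ and $\sigma X$ have the same Hodge numbers. By the Hodge index theorem, the orthogonal object $H^n(X)(m)$ is balanced. Its invariants are the classes $\varepsilon(X,\sigma)$ and $\theta(X,\sigma)$ of the introduction. We abbreviate the first to $\varepsilon(X)$, and we set
$$\Theta(X):=\theta(X,\sigma)\cdot\prod_{i>n}d\big(H^i(X)(m)\big)=\theta(X,\sigma)\cdot\prod_{i<n}d\big(H^i(X)(m)\big).$$
The two products agree by Poincar\'e duality. Both $\varepsilon$ and $\Theta$ are multiplicative in disjoint unions.

\section{Double point degenerations}

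We keep the notation of Section \ref{sect-cob}, with $n=2m$, and we put $Z:=A\cup B$. We may discard the components of $\mathcal{Y}$ which do not dominate $\mathbf{P}^1$. The conjugate $\sigma\mathcal{Y}\rightarrow\mathbf{P}^1$ is again a double point degeneration, and its fiber over $\sigma\zeta$ is $\sigma Y$.

\subsection{The limit cohomology}
Let $\Omega$ be the field of Puiseux series in $t$ which are algebraic over $\CC(t)$. These series converge. Evaluating them at a small real number $t>0$, with positive roots $t^{1/r}$, identifies the \'etale cohomology of $\mathcal{Y}_{\Omega}$ with that of the fiber $\mathcal{Y}_t$. The same holds for $\sigma\mathcal{Y}$. We let $\sigma$ act on $\Omega$ through the coefficients. This gives an isomorphism of schemes $(\sigma\mathcal{Y})_{\Omega}\rightarrow\mathcal{Y}_{\Omega}$, hence objects
$$\Hl^i:=\big(H^i(\mathcal{Y}_t(\CC),\Q(m)),\,H^i((\sigma\mathcal{Y})_t(\CC),\Q(m)),\,\varphi_{\mathrm{lim}}\big)$$
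of $\mathcal{T}$. The object $\Hl^n$ is orthogonal.

The sheaves of nearby cycles on $Z$ are $R^0\Psi(\mu_r)=\mu_r$ and $R^1\Psi(\mu_r)=(\Z/r\Z)_D$, and they vanish in higher degrees. The generator in degree $1$ is the Kummer class of a local equation of $A$. This description is invariant under $\sigma$, and it agrees with the corresponding topological description (\cite{SGA7} Expos\'es I, XIII and XIV). The specialization sequence is therefore an exact sequence in $\mathcal{T}$:
\begin{equation}\label{spec}
\cdots\rightarrow H^i(Z)(m)\stackrel{c^*}{\longrightarrow}\Hl^i\longrightarrow H^{i-1}(D)(m-1)\longrightarrow H^{i+1}(Z)(m)\rightarrow\cdots
\end{equation}
Topologically, $c:\mathcal{Y}_t(\CC)\rightarrow Z(\CC)$ is the map which collapses onto $D(\CC)$ a circle bundle $\Sigma\subset\mathcal{Y}_t(\CC)$, and which is a homeomorphism elsewhere. The submanifold $\Sigma$ is a real hypersurface with trivial normal bundle.

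\begin{lem}\label{transport}
The object $\Hl^n$ is balanced, and we have
$$\varepsilon(\Hl^n)=\varepsilon(Y),\qquad\theta(\Hl^n)=\theta(Y,\sigma),\qquad d(\Hl^i)=d(H^i(Y)(m))\ \mbox{ for all } i.$$
\end{lem}
\begin{proof}
Let $S\subset\mathbf{P}^1$ be the set of regular values of $\pi$. Choose a path from $\zeta$ to $t$ in $S(\CC)$ and a path from $\sigma\zeta$ to $t$ in $\sigma S(\CC)$. Parallel transport along these paths gives rational isomorphisms $a'$ and $a''$ from the two components of $H^i(Y)(m)$ to those of $\Hl^i$. For $i=n$ they are isometries.

The first path defines an \'etale path on $S$ from $\zeta$ to $\mathrm{Spec}(\Omega)$. The second path defines another one, through the isomorphism of schemes $\sigma S\rightarrow S$. These two \'etale paths differ by an element $\gamma\in\pi_1^{\mathrm{et}}(S,\zeta)$, and
\begin{equation}\label{gamma}
a''^{-1}\circ\varphi_{\mathrm{lim}}\circ a'=\sigma_*\circ\gamma
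\end{equation}
on $H^i(Y(\CC),\Q(m))\otimes\A$. The action of $\pi_1^{\mathrm{et}}(S,\zeta)$, followed by $\varepsilon$, by $\theta$ or by the determinant, gives continuous homomorphisms to $E$ or to $I$. They are trivial on the dense subgroup $\pi_1(S(\CC),\zeta)$, which acts by rational automorphisms. Hence they are trivial on $\gamma$.
\end{proof}

\subsection{The double point relation}

\begin{prop}\label{double}
We have $\varepsilon(Y)=\varepsilon(A)\,\varepsilon(B)\,\varepsilon(P)$ and $\Theta(Y)=\Theta(A)\,\Theta(B)\,\Theta(P)$.
\end{prop}
\begin{proof}
Put $M^i:=H^i(A)(m)\oplus H^i(B)(m)$, and consider the Mayer-Vietoris sequence
\begin{equation}\label{MV}
\cdots\rightarrow H^i(Z)(m)\longrightarrow M^i\longrightarrow H^i(D)(m)\longrightarrow H^{i+1}(Z)(m)\rightarrow\cdots
\end{equation}
Let $W\subset\Hl^n$ and $R\subset M^n$ be the images of $H^n(Z)(m)$. We claim that $R^{\perp}\subset R$ and $W^{\perp}\subset W$. This can be checked with the first fiber functor.

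The space $R$ is the kernel of $(x,y)\mapsto x_{\mid D}-y_{\mid D}$. Hence $R^{\perp}$ consists of the pairs $(i_{A*}z,-i_{B*}z)$, where $i_A$ and $i_B$ are the inclusions of $D$. The image of such a pair in $H^n(D)$ is $(c_1(N_{D/A})+c_1(N_{D/B}))\cup z=0$. This proves the first inclusion.

Let $J$ be the kernel of the restriction from $\mathcal{Y}_t(\CC)$ to $\Sigma$ in degree $n$. The pairs $(\mathcal{Y}_t(\CC),\Sigma)$ and $(Z(\CC),D(\CC))$ have the same cohomology, so $J\subset W$. By Poincar\'e duality, $J^{\perp}$ is the image of the Gysin map of $\Sigma$. This image restricts to zero on $\Sigma$, because the normal bundle is trivial. Hence $W^{\perp}\subset J^{\perp}\subset J\subset W$, which proves the claim.

Since $c_*[\mathcal{Y}_t]=[A]+[B]$, the forms on $W$ and on $R$ pull back to the same symmetric form on $H^n(Z)(m)$. The quotient $G$ of $H^n(Z)(m)$ by the radical of this form is therefore isometric both to $W/W^{\perp}$ and to $R/R^{\perp}$. Lemmas \ref{reduction} and \ref{transport} give $\varepsilon(Y)=\varepsilon(G)=\varepsilon(A)\varepsilon(B)$, and
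\begin{eqnarray*}
\Theta(Y)&=&\theta(G)\cdot d(\Hl^n/W)\cdot\prod_{i>n}d(\Hl^i),\\
\Theta(A)\,\Theta(B)&=&\theta(G)\cdot d(M^n/R)\cdot\prod_{i>n}d(M^i).
\end{eqnarray*}
We truncate (\ref{spec}) and (\ref{MV}) so that they begin with $0\rightarrow\Hl^n/W$ and $0\rightarrow M^n/R$. Taking determinants, we obtain
\begin{eqnarray*}
\Theta(Y)&=&\theta(G)\cdot\prod_{i>n}d\big(H^i(Z)(m)\big)\cdot\prod_{i\geq n-1}d\big(H^i(D)(m-1)\big),\\
\Theta(A)\,\Theta(B)&=&\theta(G)\cdot\prod_{i>n}d\big(H^i(Z)(m)\big)\cdot\prod_{i\geq n}d\big(H^i(D)(m)\big).
\end{eqnarray*}

It remains to compute the invariants of $P$. The projective bundle formula gives
$$H^i(P)(m)\simeq H^i(D)(m)\oplus H^{i-2}(D)(m-1).$$
As $\dim D=n-1$, the subobject $H^n(D)(m)$ of $H^n(P)(m)$ is isotropic of half the dimension, and the quotient is its dual. Lemma \ref{reduction} gives $\varepsilon(P)=1$ and $\theta(P,\sigma)=d(H^n(D)(m))$. Therefore
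$$\Theta(P)=\prod_{i\geq n}d\big(H^i(D)(m)\big)\cdot\prod_{i\geq n-1}d\big(H^i(D)(m-1)\big).$$
Since $I$ is killed by $2$, the proposition follows.
\end{proof}

\section{The main result}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{double}, the invariants $\varepsilon$ and $\Theta$ define homomorphisms on $\omega_n$. Following \cite{Saito12}, up to signs which play no role here, we set
$$\eta(X):=\sum_{a<m}(m-a)\,\chi(X,\Omega^a_X),\qquad\beta(X):=\frac12\sum_{i<n}(n-i)\,b_i.$$
By the Hirzebruch-Riemann-Roch theorem, the integer $\eta(X)$ is a linear combination of Chern numbers. Hence $\eta$ is also a homomorphism on $\omega_n$.

Suppose that the cohomology of $X$ is spanned by algebraic classes. Then the odd cohomology vanishes, each $H^{2a}(X)(a)$ is trivial, and $\chi(X,\Omega^a_X)=\pm b_{2a}$. Thus $\theta(X,\sigma)=1$, and (\ref{twist}) gives
\begin{equation}\label{graded}
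\varepsilon(X)=1,\qquad\Theta(X)=\kappa^{\eta(X)}.
\end{equation}
Such varieties generate $\omega_n$. Hence (\ref{graded}) holds for every $X$.

By (\ref{twist}) and (\ref{pfaff}), we have $\prod_{i<n}d(H^i(X)(m))=e(X,\sigma)\cdot\kappa^{\beta(X)}$. So it remains to check that $\eta(X)+\beta(X)\equiv h(X)$ modulo $2$; this computation is made in \cite{Saito12}, and we recall it. Hodge symmetry gives $\beta(X)=\sum_{a+b<n}(m-a)h^{a,b}$. We apply Serre duality $h^{a,b}=h^{n-a,n-b}$ to the terms with $a>m$, and we find
$$\beta(X)\equiv\sum_{a<m,\ a+b\neq n}(m-a)\,h^{a,b}\equiv\eta(X)+h(X)\pmod 2.$$
This completes the proof. \qed

\subsection{The class $e(X,\sigma)$}

\begin{prop}\label{prop-e}
Let $X$ be a smooth projective complex variety of even dimension.
\begin{enumerate}
\item The class $e(X,\sigma)$ lies in the image of $\prod_{\ell}\{\pm1\}$.
\item Let $X_0$ be a product of smooth projective curves, smooth projective surfaces, abelian varieties, and smooth projective varieties whose cohomology is spanned by algebraic classes. If $X=X_0$, or if $X$ is a complete intersection of ample divisors in $X_0$, then $e(X,\sigma)=1$.
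\end{enumerate}
\end{prop}
\begin{proof}
By the hard Lefschetz theorem, $H^{2a}(X)(a)$ is isomorphic to its dual. The square of its determinant $\delta\in\A^{\times}$ is therefore a rational number. This number is a square in every $\Q_{\ell}$, hence in $\Q$. So $\delta\in\Q^{\times}\cdot\prod_{\ell}\{\pm1\}$, which proves (1).

An isomorphism (\ref{pfaff}) exists when $i$ is odd, and when the cohomology of degree $i$ is algebraic. It also exists when $i$ is even and equal to the dimension, because $\varepsilon=1$. So it exists in every degree for curves and surfaces. Since the cohomology of an abelian variety is the exterior algebra on $H^1$, it exists in every degree for abelian varieties. By the K\"unneth formula, it exists in every degree for $X_0$. By the weak Lefschetz theorem, it exists for $X$ in all degrees $i<n$. Then $\det(H^{2a}(X)(a))$ is trivial for $a<m$, which proves (2).
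\end{proof}

\section{Surfaces and the real place}

Let $X$ be a smooth projective surface. We also write $T(X)$ for the orthogonal complement of the divisor classes in the object $H^2(X)(1)$ of $\mathcal{T}$. It is a balanced orthogonal object, and we give its two components their Hodge orientations. We set
$$\tau(X):=\theta^+(T(X))\cdot\kappa^{p_g(X)}\in I^+.$$
Theorem \ref{surfaces} asserts that $\tau(X)=1$. This is clear when $p_g(X)=0$, since then $T(X)=0$. It holds in particular for the ruled surface $P$ of a double point degeneration, and for the generators of $\omega_2$ given in Section \ref{sect-cob}. Theorem \ref{surfaces} is therefore a consequence of the following proposition.

\begin{prop}
For a double point degeneration of surfaces, we have $\tau(Y)=\tau(A)\,\tau(B)$.
\end{prop}
\begin{proof}
Fix an ample class $\xi$ on $\mathcal{Y}$. Let $V\subset H^2(Y)(1)$ and $\Vl\subset\Hl^2$ be the kernels of the cup product with $\xi$. The object $V$ is the orthogonal sum of $T(Y)$ and of a trivial negative definite object, so $\theta^+(V)=\theta^+(T(Y))$. We orient $\Vl$ by the Hodge orientations of $\mathcal{Y}_t$ and $(\sigma\mathcal{Y})_t$. The Hodge orientation varies continuously in a family. It is thus preserved by the maps $a'$ and $a''$ of (\ref{gamma}), and by the topological monodromy. The proof of Lemma \ref{transport} now gives
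\begin{equation}\label{s1}
\theta^+(\Vl)=\theta^+(T(Y)).
\end{equation}

We use the limit mixed Hodge structures on the two components of $\Hl^2$, with Hodge filtration $F$. Let $\nu$ be the logarithm of the local monodromy, which is unipotent. We need the following results (\cite{Schmid} Sections 4 and 6, \cite{PS} Chapter 11).
\begin{itemize}
\item The cup product and the maps in (\ref{spec}) and (\ref{MV}) are morphisms of mixed Hodge structures, and $\nu$ lowers weights by $2$.
\item For $\mathrm{Im}(z)$ large, the filtration $e^{z\nu}F$ is a pure Hodge structure on $\Vl$ polarized by $-q$. It lies in the same component of the period domain as the Hodge structure of the nearby fiber.
\end{itemize}
Let $W$, $R$ and $G$ be as in the proof of Proposition \ref{double}. The group $H^2(Z)(1)$ has weights $\leq0$, and $H^1(D)$ has weight $1$. So $W$ is the part of $\Hl^2$ of weights $\leq0$. By duality, $W^{\perp}$ is the part of weights $\leq-1$. The quotient $Q:=\Hl^2/W$ is a subobject and a Hodge substructure of $H^1(D)$. Let $2g$ be its dimension. Its dual $W^{\perp}$ satisfies $F^1W^{\perp}=0$.

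Transcendental classes restrict to zero on $D$. Hence $G=R/R^{\perp}$ is the orthogonal sum of $T(A)$, of $T(B)$, and of a trivial object of Hodge type $(0,0)$. The orthogonal complement of $\Vl$ in $\Hl^2$ is $\xi\cup H^0$, which has type $(0,0)$. Put $W_V:=W\cap\Vl$. Since $T(A)$ and $T(B)$ contain no non-zero rational class of type $(0,0)$, we obtain
$$\Vl/W_V=Q,\qquad W_V/W^{\perp}=T(A)\oplus T(B)\oplus G_0,$$
where $G_0$ is trivial and of type $(0,0)$. Moreover $W^{\perp}$ is the orthogonal of $W_V$ in $\Vl$. As $\nu$ acts trivially on the graded pieces, we have on each component an exact sequence of complex vector spaces
\begin{equation}\label{s2}
0\longrightarrow H^{2,0}(A)\oplus H^{2,0}(B)\longrightarrow e^{z\nu}F^1\Vl\longrightarrow F^1Q\longrightarrow0.
\end{equation}
In particular
\begin{equation}\label{s3}
p_g(Y)=p_g(A)+p_g(B)+g.
\end{equation}
A maximal positive subspace of $W_V/W^{\perp}$ has dimension $2p_g(Y)-2g$, so (\ref{s3}) shows that $G_0$ is negative definite.

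For $\mathrm{Im}(z)$ large, the map $x\mapsto x+\overline{x}$ identifies $e^{z\nu}F^1\Vl$ with a maximal positive subspace $U$. The complex orientation of $U$ is the Hodge orientation of the nearby fiber, since the two Hodge structures lie in the same component. The same map identifies (\ref{s2}) with the sequence (\ref{orient}) for $U$ and $W_V$. Hence the orientation of $\Vl$ is induced by the Hodge orientations of $T(A)$ and $T(B)$, and by the orientation of $Q_{\R}$ which comes from $F^1Q$. By Lemma \ref{reduction},
\begin{equation}\label{s4}
\theta^+(\Vl)=\theta^+(T(A))\cdot\theta^+(T(B))\cdot d^+(Q).
\end{equation}

Finally, the cup product on $D$ restricts to an alternating pairing $Q\otimes Q\rightarrow\Q(-1)$ in $\mathcal{T}$, which polarizes both components. Its Pfaffian is an isomorphism $\det Q\simeq\Q(-g)$. By the Riemann bilinear relations, this isomorphism takes the orientations of the two components to the same orientation of $\R(-g)$. Hence $d^+(Q)=\kappa^{g}$. The proposition follows from (\ref{s1}), (\ref{s3}) and (\ref{s4}).
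\end{proof}

\section{Lattices and period spaces}

\subsection{Proof of Theorem \ref{lattices}}
The object $H^n(X)(m)$ is the orthogonal sum of the trivial object spanned by $N$ and of $M:=(T_{\Q},T^{\sigma}_{\Q},\sigma_*)$. So $M$ is balanced, and Theorem \ref{main} gives $\varepsilon(M)=1$ and $\theta(M)=\kappa^{h(X)}$. Choose an isometry $u:T^{\sigma}_{\Q}\rightarrow T_{\Q}$ and put $g:=u\circ\sigma_*\in O^0$. Since $\sigma_*$ maps $T\otimes\Zh$ onto $T^{\sigma}\otimes\Zh$, we have $u(T^{\sigma})=gT$. Assertion (1) now follows from Proposition \ref{prop-genus}.

Assume (2)(a). By Proposition \ref{prop-genus}, the element $g$ is a limit of rational isometries. Hence the restriction of $\sigma_*$ to $T\otimes\A$ is a limit of isometries $v:T_{\Q}\rightarrow T^{\sigma}_{\Q}$. Let $w:\Lambda(X)_{\Q}\rightarrow\Lambda(\sigma X)_{\Q}$ be equal to $\sigma_*$ on $N$ and to $v$ on $T$. The adelic isometries which preserve $\Lambda(X)\otimes\Zh$ and are congruent to $1$ modulo $r$ form an open subgroup. For $v$ close enough to $\sigma_*$, the element $\sigma_*^{-1}w$ lies in this subgroup. Then $w$ maps $\Lambda(X)$ onto $\Lambda(\sigma X)$ and has the required properties.

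Conversely, (2)(b) shows that $\sigma_*$ is a limit of rational isometries. By continuity $\theta(X,\sigma)=1$, and Theorem \ref{main} gives (2)(a). \qed

\subsection{Proof of Corollary \ref{cor-surf}}
We take for $N$ the N\'eron-Severi lattice. Then $T=T(X)$ has signature $(2p_g,h^{1,1}-\rho)$, so it is indefinite of rank $\geq3$. We have $h(X)=p_g$ and $e(X,\sigma)=1$. Since $\kappa$ is surjective, Theorem \ref{lattices}(1) gives (1) and the first sentence of (2). If $X$ is defined over $k\subset\CC$, then $\sigma X\simeq X$ for all $\sigma\in\mathrm{Aut}(\CC/k)$. When $p_g$ is odd, all these automorphisms fix $F(T)$, so $F(T)\subset k$. The degree of $F(T)$ is the number of classes in the genus, and this completes (2).

By Freedman's theorem (\cite{FQ} Theorem 10.1), every isometry between the intersection forms of two closed, oriented, simply connected smooth $4$-manifolds is induced by an orientation preserving homeomorphism. So (3) follows from Theorem \ref{lattices}(2). \qed

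\subsection{Components of period spaces}
Let $V$ be a quadratic space over $\Q$ of signature $(2p,s)$ with $p,s\geq1$, and fix a positive orientation of $V_{\R}$. Let $\mathcal{D}$ be the space of Hodge structures of weight $0$ on $V$, polarized by $-q$, with Hodge numbers $(p,s,p)$. It has two connected components. We put $\sgn(x)=1$ if the Hodge orientation of $x\in\mathcal{D}$ is the fixed one, and $\sgn(x)=-1$ otherwise. For a compact open subgroup $K\subset\SO(V)(\A)$, consider
$$S_K:=\SO(V)(\Q)\backslash\big(\mathcal{D}\times\SO(V)(\A)/K\big).$$
By strong approximation, $(x,g)\mapsto\sgn(x)\theta^+(g)$ identifies $\pi_0(S_K)$ with $I^+/\theta^+(K)$.

A \emph{marked surface} is a connected smooth projective surface $X$ with the following data: a subspace $N\subset NS(X)_{\Q}$ containing an ample class, and an isometry $\alpha:V\otimes\A\rightarrow N^{\perp}\otimes\A$ such that $u\alpha\in\SO(V)(\A)$ for some rational isometry $u:N^{\perp}\rightarrow V$. Here $N^{\perp}$ is taken in $\Lambda(X)_{\Q}$. If $x$ is the Hodge structure of $N^{\perp}$, then the \emph{period point} $[u(x),u\alpha]\in S_K$ does not depend on $u$.

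\begin{cor}\label{cor-period}
If $(X,N,\alpha)$ is a marked surface, then so is $(\sigma X,\sigma_*N,\sigma_*\alpha)$. The components of $S_K$ which contain their period points differ by $\kappa(\sigma)^{p}$.
\end{cor}
\begin{proof}
Let $M:=(N^{\perp},(\sigma_*N)^{\perp},\sigma_*)$. It is the orthogonal sum of $T(X)$ and of a trivial negative definite object. We have $\varepsilon(M)=1$ by Theorem \ref{main}, and $\theta^+(M)=\kappa^p$ by Theorem \ref{surfaces}. The first equality provides a rational isometry $u':(\sigma_*N)^{\perp}\rightarrow V$ with $u'\sigma_*\alpha\in\SO(V)(\A)$. The two components then differ by $\sgn(u^{-1}u')\,\theta^+(u^{-1}u'\sigma_*)=\theta^+(M)$.
\end{proof}

\section{Examples}

In this section $T$ is as in Theorem \ref{lattices}. In particular it is indefinite of rank $\geq3$; our results do not determine the isometry class of a definite lattice.

\subsection{Hypersurfaces and double planes}
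Let $X$ be the minimal resolution of a surface of degree $d$ in $\mathbf{P}^3$ with at most rational double points. Then $p_g=\binom{d-1}{3}$, which is odd exactly when $4$ divides $d$. For every other degree, the lattice $T$ is invariant under conjugation.

Let $X$ be the minimal resolution of the double plane branched along a curve of degree $2k$ with simple singularities. Then $p_g=\binom{k-1}{2}$. So $T$ cannot distinguish conjugate curves whose degree is congruent to $2$ or $4$ modulo $8$.

For smooth fourfolds in $\mathbf{P}^5$ of degrees $3$, $4$, $5$ and $6$, the integer $h(X)=2h^{0,4}+h^{1,3}$ is $1$, $21$, $120$ and $428$ respectively. Hence the lattices $T^{\sigma}$ fill out a genus for cubics and quartics, and are all isometric for quintics and sextics.

\subsection{An obstruction to descent}
Let $p\equiv1$ mod $8$ be a prime. Assume that $T$ is unimodular at every odd prime $\ell\neq p$, and that $T\otimes\Z_p\simeq\langle1,p,\ldots,p^{s-1}\rangle$, where $s$ is the rank. By Hilbert reciprocity, $\psi(x):=\prod_{\ell}(x_{\ell},p)_{\ell}$ is a character of $I$, and $\psi(\kappa(\sigma))=\sigma(\sqrt{p})/\sqrt{p}$. We claim that $\psi$ is trivial on $\theta(O^0_T)$.

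The factor at $2$ is trivial, because $p$ is a square in $\Q_2$. At an odd prime $\ell\neq p$, the spinor norms are units. The automorphism group of $T\otimes\Z_p$ is generated by the reflections it contains (\cite{OMeara} \S92). Suppose that $s_v$ is such a reflection, with $v=(v_j)$ primitive, and let $i$ be the valuation of $q(v,v)$. Then $p^i$ divides every $p^jv_j$, and it follows that $q(v,v)\equiv p^iv_i^2$ modulo $p^{i+1}$. So $sp(s_v)$ is the class of $\pm p^i$. The claim follows, since $(-1,p)_p=(p,p)_p=1$.

Therefore $\sqrt{p}\in F(T)$. By Corollary \ref{cor-surf}, a surface of odd geometric genus with such a transcendental lattice can only be defined over fields which contain $\sqrt{p}$.

\begin{thebibliography}{99}

\bibitem{CM} Ph. Cassou-Nogu\`es and B. Morin, \emph{Tannakian twists of quadratic forms and orthogonal Nori motives}, arXiv:1511.03022.

\bibitem{Deligne79} P. Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, Part 2, Amer. Math. Soc., 1979.

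\bibitem{EJ} A.-S. Elsenhans and J. Jahnel, \emph{On the characteristic polynomial of the Frobenius on \'etale cohomology}, Duke Math. J. 164 (2015); arXiv:1106.3953.

\bibitem{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem{SGA7} A. Grothendieck, P. Deligne and N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7)}, Lecture Notes in Math. 288 and 340, Springer.

\bibitem{LM} M. Levine and F. Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem{LP} M. Levine and R. Pandharipande, \emph{Algebraic cobordism revisited}, Invent. Math. 176 (2009).

\bibitem{OMeara} O. T. O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.

\bibitem{Pal} A. P\'al, \emph{A signature theorem in positive characteristic}, arXiv:2612.48657.

\bibitem{Patrikis} S. Patrikis, \emph{Variations on a theorem of Tate}, Mem. Amer. Math. Soc. 258 (2019).

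\bibitem{PS} C. Peters and J. Steenbrink, \emph{Mixed Hodge structures}, Springer, 2008.

\bibitem{Rizov} J. Rizov, \emph{Complex multiplication for K3 surfaces}, preprint, 2005.

\bibitem{Saito94} T. Saito, \emph{Jacobi sum Hecke characters, de Rham discriminant, and the determinant of $\ell$-adic cohomologies}, J. Algebraic Geom. 3 (1994).

\bibitem{Saito12} T. Saito, \emph{The second Stiefel-Whitney classes of $\ell$-adic cohomology}, arXiv:1012.1922.

\bibitem{ST} T. Saito and T. Terasoma, \emph{Determinant of period integrals}, J. Amer. Math. Soc. 10 (1997).

\bibitem{Schmid} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem{Schutt} M. Sch\"utt, \emph{Fields of definition of singular K3 surfaces}, Commun. Number Theory Phys. 1 (2007).

\bibitem{Serre64} J.-P. Serre, \emph{Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris 258 (1964).

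\bibitem{Serre94} J.-P. Serre, \emph{Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations $\ell$-adiques}, Proc. Sympos. Pure Math. 55, Part 1, Amer. Math. Soc., 1994.

\bibitem{Shimada} I. Shimada, \emph{Transcendental lattices and supersingular reduction lattices of a singular K3 surface}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem{Stong} R. Stong, \emph{Notes on cobordism theory}, Princeton University Press, 1968.

\end{thebibliography}

\end{document}
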